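\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[Smoothness of all irrational Arnold tongues]{Renormalization of families and smoothness of all irrational Arnold tongues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
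\begin{abstract}
We prove that every irrational Arnold tongue in the standard family of circle diffeomorphisms is a $C^\infty$ curve. No arithmetic condition on the rotation number is needed. We also show that this fails once a second harmonic is added to the family: there, the known $C^1$ regularity is optimal.
\end{abstract}
\maketitle

\section{Introduction}

The parameter plane of the standard family
$$f_{a,b}(z)=z+a+\frac b{2\pi}\sin2\pi z$$
is divided into level sets of the rotation number, called Arnold tongues. For real $a$ and $-1<b<1$, the map $f_{a,b}$ is a lift of an analytic circle diffeomorphism. Its rotation number $\rot f_{a,b}\in\RR$ is continuous in $(a,b)$ and non-decreasing in $a$. A rational tongue is a region $a^-_{p/q}(b)\le a\le a^+_{p/q}(b)$, whose sides are analytic for $b\ne0$ (see \cite{Ba}). An irrational tongue is the graph $a=a_\alpha(b)$ of an even function, and $a_\alpha\to a^\pm_{p/q}$ as $\alpha\to p/q$ from the right or from the left. This paper is about the smoothness of $a_\alpha$.

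For a general irrational $\alpha$, the best known result is that $a_\alpha$ is $C^1$. It is due to Douady and Yoccoz \cite{DY} and to Slammert (see the account in \cite{GY2}), and it holds in any smooth monotone family of diffeomorphisms. Goncharuk and Yampolsky \cite{GY2,GY3} extended it to the critical maps at $b=1$.

Higher regularity has so far come from linearization. Risler \cite{Ri} proved that $a_\alpha$ is analytic on $(-1,1)$ if $\alpha$ belongs to the Herman class of Yoccoz \cite{Y2}, and analytic near $b=0$ if $\alpha$ is a Brjuno number. Other proofs use quasiconformal surgery \cite{FG} or hyperbolicity of renormalization \cite{GY1}. The higher smoothness at $b=1$ studied in \cite{LL,GY2} also concerns Diophantine numbers. These methods do not apply to a topologically generic $\alpha$, for which the conjugacy to a rotation may be singular.

We show that in the standard family, smoothness of the tongues does not depend on arithmetic.

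\begin{theorem}\label{th-main}
For every irrational $\alpha$, the function $a_\alpha$ is $C^\infty$ on $(-1,1)$.

Moreover, given $\bar b<1$ and $\sigma>3$, there are a constant $C$ and an open interval $I\ni\alpha$ such that for all irrational $\beta\in I$,
\begin{equation}\label{eq-gevrey}
|a_\beta^{(l)}(b)|\le C^{l+1}(l!)^\sigma b^{-l},\qquad 0<b\le\bar b,\quad l\ge0.
\end{equation}
The same bounds hold for $a^\pm_{p/q}$ with $p/q\in I$.
\end{theorem}

Thus every irrational tongue belongs to the Gevrey classes of order greater than $3$ on $(0,1)$. On compact subsets of $(0,1)$, it is the $C^\infty$ limit of the neighboring tongues. On the whole interval $(-1,1)$, the class $C^\infty$ cannot be improved.

\begin{proposition}\label{prop-sharp}
Let $(L_l)$ be any positive sequence. For a residual set of $\alpha$, there is no $k>1$ such that $|a_\alpha^{(l)}(b)|\le k^{l+1}L_l$ for all $l\ge0$ and $|b|<1/k$. In particular, a generic tongue is not analytic.
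\end{proposition}

Theorem \ref{th-main} is not a general fact about analytic families. Consider
$$f_{a,\bb}(x)=x+a+\Re\bigl(b_1e^{2\pi ix}+b_2e^{4\pi ix}\bigr),\qquad \bb=(b_1,b_2)\in\CC^2,\quad|\bb|<1/20.$$
Its irrational tongues are graphs of $C^1$ functions $a_\alpha(\bb)$, by \cite{DY}.

\begin{theorem}\label{th-two}
Let $\omega$ be any modulus of continuity. For a residual set of $\alpha$, there is no neighborhood of $\bb=0$ on which $\nabla a_\alpha$ has modulus of continuity $O(\omega)$. In particular, a generic tongue of this family is not $C^{1+\eps}$ for any $\eps>0$.
\end{theorem}

\begin{remark}
We make no claim at the critical parameters $b=\pm1$, and we do not know whether the exponent $3$ in Theorem \ref{th-main} is optimal.
\end{remark}

We renormalize whole holomorphic families, using the geometric renormalization of Yoccoz \cite{Y2}; its dependence on parameters was studied in \cite{Ri,GY1}. Each step gives a holomorphic approximation to the tongue. A difficulty arises only when the renormalized rotation number is extremely small. Then the family is close to a parabolic bifurcation, and the complex neighborhood of $b$ has to shrink. We prove that a step which moves the approximation by $e^{-m}$ shrinks this neighborhood only by a factor of order $m^2$.

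Two properties of the standard family make this possible, and both reflect the fact that it has a single pair of critical points. First, a deep renormalization with a fixed point differs from the identity by an almost pure sinusoid. Second, the amplitude of this sinusoid is, up to a bounded factor, a monotone function of $b$. The proof of the first property combines Fatou's critical point argument with a rescaling of Wiman--Valiron type \cite{Ha}. The second uses a quasiconformal deformation, of the kind applied to this family in \cite{EKT,FG}.

The paper is organized as follows. Section \ref{sec-prelim} sets up renormalization and collects the analytic tools. The two properties above are proved in \S\ref{sec-shape} and \S\ref{sec-height}. In \S\ref{sec-families} we state the inductive step (Theorem \ref{th-step}) and deduce Theorem \ref{th-main} from it. The inductive step is proved in \S\ref{sec-step}. Finally, \S\ref{sec-sharp} contains the proofs of Proposition \ref{prop-sharp} and Theorem \ref{th-two}.

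\section{Renormalization of circle diffeomorphisms}\label{sec-prelim}

\subsection{Definitions}
Put $T(z)=z+1$ and $\Pi_h=\{|\Im z|<h\}$. We write $D(z,r)$ for an open disc and $D_r$ for $D(0,r)$. A holomorphic map, or family of maps, is \emph{real} if it commutes with complex conjugation. The constants in $O(\cdot)$ and $\asymp$ are absolute unless stated otherwise.

A \emph{near-rotation of height $M$} is a holomorphic map $g\colon\Pi_M\to\CC$ that commutes with $T$ and satisfies $|g'-1|\le1/2$. Its \emph{mean} is $s=\int_0^1(g(x)-x)\,dx$. Estimating Fourier coefficients, we see that $P=g-\id-s$ satisfies
\begin{equation}\label{eq-decay}
|P(z)|,\ |P'(z)|\le2e^{-2\pi(M-|\Im z|)}\qquad\text{for }|\Im z|\le M-1.
\end{equation}

\begin{definition}
A \emph{type} is a quadruple of integers $(\hat p,\hat q,p,q)$ with $p\hat q-\hat pq=\pm1$ and $|\hat q|\le|q|$. For a real map $f=f_{a,b}$ with $|b|<1$, put
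$$B=T^{-\hat p}f^{\hat q},\qquad F=T^{-p}f^q.$$
A real near-rotation $g$ of height $M$ is a \emph{renormalization} of $f$ of this type if there is an analytic diffeomorphism $\Psi$ of $\RR$, called the \emph{chart}, which extends univalently to $D_M$ and satisfies
$$\Psi\circ T=B\circ\Psi,\qquad\Psi\circ g=F\circ\Psi\qquad\text{on }\RR.$$
\end{definition}

The maps $B,F$ generate the same group as $T,f$, and
\begin{equation}\label{eq-rot}
\rot g=\frac{q\rot f-p}{\hat q\rot f-\hat p}.
\end{equation}
The \emph{flip} replaces $g,\Psi,B$ by $-g(-z),\Psi(-z),B^{-1}$. It changes the sign of the mean and the orientation of the chart.

Suppose that $g$ has a real fixed point and $M$ is large. By \eqref{eq-decay}, the displacement $V=g-\id$ satisfies
\begin{equation}\label{eq-small}
|V|,\ |V'|\le e^{-2M}\quad\text{on }\Pi_{3M/5}.
\end{equation}
Hence $g^{-1}$ is a renormalization of height $M/2$, with $F^{-1}$ in place of $F$ and with displacement $-V\cdot(1+O(e^{-2M}))$. Passing to $g^{-1}$ if needed, we can arrange that $q>0$.

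We will also use a covering property of the maps $z\mapsto z+a+\phi(z)$ of the cylinder $\CC/\ZZ$, where $a\in\CC$ and $\phi$ is a non-constant real trigonometric polynomial. The derivative of such a map tends to infinity at both ends, so lifts of paths of finite length cannot escape. Thus there are no asymptotic values in the cylinder, and there are finitely many critical values. Consequently, for the map and for each of its iterates:
\begin{equation}\label{eq-proper}
\parbox{0.8\textwidth}{every point has a neighborhood such that each component of its preimage is mapped properly onto it.}
\end{equation}

\subsection{Fatou coordinates}
The following construction is standard (compare \cite{Sh,Y2}).

\begin{lemma}\label{lem-fatou}
For every small $\eta>0$ there is $\delta>0$ with the following property. Let $N\ge1/\delta$, and let $G$ be holomorphic on $D_N$ with $|G(t)-t-1|\le\delta$. Then there is a univalent map $\Phi$ on $D_{(1-\eta)N}$ such that
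$$\Phi(0)=0,\qquad|\Phi'-1|\le\eta,\qquad\Phi\circ G=\Phi+1.$$
It depends holomorphically on $G$, and it is real if $G$ is real.
\end{lemma}

\begin{proof}
Put $\Xi(x+iy)=(1-x)iy+xG(iy)$ for $0\le x\le1$, and extend $\Xi$ to $D_{(1-\eta/4)N}$ by $\Xi(t+n)=G^n(\Xi(t))$. Along these orbits $G'=1+O(\delta/(\eta N))$, so the differential of $\Xi$ is $O(\delta/\eta)$-close to the identity. Thus $\Xi$ is a quasiconformal embedding with a small $1$-periodic Beltrami coefficient. Extend this coefficient periodically to a strip, and by zero outside it.

The solution $h$ of the Beltrami equation that fixes $0$ and $1$ commutes with $T$. In particular it fixes $\lfloor N\rfloor$, so $h(Nt)/N\to t$ uniformly on $D_1$ as $\delta\to0$. Put $\Phi=h\circ\Xi^{-1}$; the bound on $\Phi'$ follows from Cauchy's estimate. Both $\Xi$ and $h$ depend holomorphically on $G$ and respect real symmetry. Differentiating $\Phi\circ\Xi=h$ in the parameter shows that the same is true of $\Phi$.
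\end{proof}

Suppose that $\varphi$ is univalent on $D(t_0,N)$, and $\varphi(t_1)=\varphi(t_0)+1$ for some $t_1=t_0+1+O(\delta)$. The Koebe distortion theorem gives
\begin{equation}\label{eq-koebe}
\varphi'(t)=1+O\Bigl(\delta+\frac{1+|t-t_0|}N\Bigr)\qquad\text{for }|t-t_0|\le N/2.
\end{equation}

\subsection{Long compositions}

\begin{lemma}\label{lem-perturb}
Let $f$ be entire, and let $\Psi_j=f^j\circ\Psi_0$, $0\le j\le q$, be holomorphic on $D_R$. Assume that $|\Psi_j'/d_j-1|\le\eta\le1/10$ there, where the $d_j$ are real numbers of the same sign. Put $S_j=\sum_{i=1}^j1/d_i$. If $\tau\in\CC$, $|\tau S_q|\le1$, $z\in D_{R-2}$ and $0\le i\le j\le q$, then
$$(f+\tau)^{j-i}(\Psi_i(z))=\Psi_j(z'),\qquad z'=z+\tau(S_j-S_i)(1+O(\eta)).$$
\end{lemma}

\begin{proof}
We have $f(\Psi_{l-1}(\zeta))+\tau=\Psi_l(\zeta)+\tau=\Psi_l\bigl(\zeta+\tau d_l^{-1}(1+O(\eta))\bigr)$. Add up these displacements for $i<l\le j$.
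\end{proof}

Now let $f=f_{a,b}$, $|b|<1$, have an irrational rotation number with convergents $p_n/q_n$. Put $F_n=T^{-p_n}f^{q_n}$, $\ell=F_n(0)$ and $\bar\ell=\max_\RR|F_n-\id|$. Then $\bar\ell\to0$ as $n\to\infty$. For $0\le j\le q_{n+1}$, put $\Psi_j(z)=f^j(\ell z)$ and $d_j=\Psi_j'(0)$. We use the classical estimates
\begin{equation}\label{eq-HY}
\sum_j|d_j|\le C_f,\quad|d_j|\le C_f\bar\ell,\quad
\Bigl|\frac{\Psi_j''(0)}{\Psi_j'(0)}\Bigr|\le C_f\bar\ell^{1/2},\quad\max_\RR|\log F_n'|\le C_f\bar\ell^{1/2}.
\end{equation}
The first two come from Denjoy theory. The last two are due to Herman \cite{He} and Yoccoz \cite{Y1} (see also \cite[\S3]{Y2}). All four hold for any $C^3$ diffeomorphism with irrational rotation number.

\begin{lemma}\label{lem-affine}
For every $R$, we have $\Psi_j'/d_j\to1$ as $n\to\infty$, uniformly on $D_R$ and uniformly in $0\le j\le q_{n+1}$.
\end{lemma}

\begin{proof}
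Suppose that $|\Psi_i'|\le2|d_i|$ on $D_R$ for all $i<j$. For large $n$, the sets $\Psi_i(D_R)$ lie in a strip where $f'\ne0$ and the Schwarzian derivative $Sf$ is bounded. By the chain rule and \eqref{eq-HY}, $|S\Psi_j|\le C_f'\sum_id_i^2=o(1)$ on $D_R$. The function $N=\Psi_j''/\Psi_j'$ satisfies $N'=N^2/2+S\Psi_j$ and $N(0)=o(1)$. Hence $N=o(1)$ on $D_R$. This gives the assertion for $j$ and continues the induction.
\end{proof}

\subsection{A model flow}

\begin{lemma}\label{lem-prep}
Let $V$ be holomorphic and $1$-periodic on $\Pi_2$. Assume that $|V-\eps(\kappa_0+\cos2\pi z)|\le\delta\eps$ there, where $|\kappa_0|\le3$ and $\delta$ is small. Then on $\Pi_1$,
$$V=U\cdot\eps\bigl(\kappa+\cos2\pi(z-\zeta)\bigr),\qquad U-1,\ \kappa-\kappa_0,\ \zeta=O(\delta).$$
Here $U,\kappa,\zeta$ depend holomorphically on $V$, and are real if $V$ is real.
\end{lemma}

\begin{proof}
By Rouch\'e's theorem, $V$ has exactly two zeros $y_1,y_2$ in $\Pi_1/\ZZ$, written in the coordinate $y=e^{2\pi iz}$. Their symmetric functions are given by contour integrals. So the coefficients of $(y-y_1)(y-y_2)$ are holomorphic in $V$ and $O(\delta)$-close to those of $y^2+2\kappa_0y+1$. Write this polynomial as $y^2+2\kappa e^{2\pi i\zeta}y+e^{4\pi i\zeta}$. The resulting quotient $U$ is holomorphic. It equals $1+O(\delta)$ on $\partial\Pi_1$, and hence on $\Pi_1$.
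\end{proof}

For $\eps>0$ and $|\arg u|<\pi/4$, consider the vector field
$$Q_u(z)=\sqrt{\eps^2+u^{-2}}+\eps\cos2\pi z.$$
We also allow $u=+\infty$, and then read $u\RR$ as $\RR$ and $u\ZZ$ as $\{0\}$.

\begin{lemma}\label{lem-flow}
There is a small absolute constant $c>0$ with the following property. Let $|\arg u|\le c$, let $\gamma$ be within a factor $2$ of $\max(\eps,1/|u|)$, and put
$$\Omega_u=\bigl\{t:\dist(t,u\RR)<c\bigl(\gamma^{-1}+\dist(t,u\ZZ)\bigr)\bigr\}.$$
\begin{enumerate}
\item[(a)] The solution of $Z'=Q_u(Z)$, $Z(0)=0$, is holomorphic on $\Omega_u$ and takes values in $\Pi_{1/20}$. We have $Z'\ne0$, $Z'=O(\gamma)$ and $Z''/Z'=O(\gamma)$. If $u\ne\infty$, then $Z(t+u)=Z(t)+1$. If $u=\infty$, then $\tan\pi Z(t)=2\pi\eps t$.
\item[(b)] Let $g=\id+UQ_u$ on $\Pi_{1/20}$, where $U$ is holomorphic and $1$-periodic, $|U-1|\le\delta$, and $\gamma\le\delta$ with $\delta$ small. Then there is a holomorphic map $G$ on $\Omega_u$ with
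$$Z\circ G=g\circ Z,\qquad G(t)=t+1+O(\delta).$$
It commutes with $t\mapsto t+u$ if $u\ne\infty$. It depends holomorphically on $u$ and $U$, and is real when they are.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $u\ne\infty$; the other case follows by passing to the limit. Put $\lambda=\eps u+\sqrt{1+\eps^2u^2}$ and $\xi=t/u=x+iy$. Then $|\lambda|\ge1$, $|\lambda|\asymp\gamma|u|$ and $|\arg\lambda|\le c$. The solution is given by
$$\tan\pi Z=\lambda\tan\pi\xi,\qquad\frac{dZ}{d\xi}=\frac\lambda{N(\xi)},\qquad N(\xi)=\cos^2\pi\xi+\lambda^2\sin^2\pi\xi.$$
Let $d=\dist(x,\ZZ)$. On $\Omega_u$ we have $|y|=O(c)(|\lambda|^{-1}+d)$. In this range
$$|N(x)|\asymp(1+|\lambda|d)^2,\qquad|N(x+iy)-N(x)|=O(c)(1+|\lambda|d)^2.$$
For small $c$, it follows that $Z$ is holomorphic, and that it changes by $O(c)$ between $\xi=x$ and $\xi=x+iy$. For real $\xi$ we have $\tan\pi Z\in\lambda\RR\cup\{\infty\}$, so $\Im Z=O(c)$. The bounds on the derivatives follow from $Z'=Q_u(Z)$ and $Z''/Z'=Q_u'(Z)$. The difference $Z(t+u)-Z(t)$ is an integer, continuous in $u$, and it equals $1$ for real $u$.

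(b) Choose $c$ so that (a) also holds with $2c$. For $t\in\Omega_u$ and $|\zeta|\le2$,
$$Z(t+\zeta)=Z(t)+Z'(t)(\zeta+O(\gamma)),\qquad g(Z(t))=Z(t)+Z'(t)U(Z(t)).$$
By Rouch\'e's theorem, these are equal for a unique $\zeta$, and $\zeta=1+O(\delta)$.
\end{proof}

\section{The shape of renormalizations in a rational tongue}\label{sec-shape}

\begin{theorem}\label{th-shape}
For every $\delta>0$ there is $M_\delta$ such that the following holds. Let $0<b<1$, and let $g$ be a renormalization of $f=f_{a,b}$ of height $M\ge M_\delta$ which has a real fixed point. Put $V=g-\id$. Then there is a real trigonometric polynomial $V_0$ of degree at most $1$ such that
$$|V-V_0|\le\delta\max_\RR|V|\quad\text{on }\Pi_3.$$
\end{theorem}

The idea is that a higher harmonic would let us create two attracting cycles in the upper half-plane, each of which has to attract the upper critical point.

\begin{proof}
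Consider a sequence of such renormalizations with $M\to\infty$. We omit the index, and $o(1)$ refers to this sequence. We may assume that $q>0$ and that $\Psi$ is increasing. Since $f^q$ is not injective on $\CC$, we have $V\not\equiv0$.

\step{Step 1. The charts along the orbit.}
Put $\Psi_j=f^j\circ\Psi$ and $d_j=\Psi_j'(0)>0$ for $0\le j\le q$. The map $\Psi_q=\Psi\circ g+p$ is univalent on $D_{M/2}$, hence so are all the $\Psi_j$. Let $\Delta=D_{M^{2/5}}$. By Koebe's theorem,
$$\Psi_j'=d_j(1+o(1))\quad\text{on }10\Delta,\text{ uniformly in }j.$$
If $x_0\in[0,1)$ is fixed by $g$, then $\Psi([x_0,x_0+1])$ is $F$-invariant, and its images under the powers of $B$ cover $\RR$. Therefore
\begin{equation}\label{eq-cover}
\RR=\bigcup_{0\le i<q}\Psi_i([0,2])+\ZZ.
\end{equation}

We claim that if $z,z'\in\Delta$, $0\le i,j<q$, $k\in\ZZ$ and $\Psi_i(z)=\Psi_j(z')+k$, then for some $m\in\ZZ$,
\begin{equation}\label{eq-overlap}
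z-z'=m+o(1),\qquad\Im z=(1+o(1))\Im z',\qquad m=0\Rightarrow z=z'.
\end{equation}
Indeed, write $T^kf^{j-i}=B^mF^l$. Then $j-i=m\hat q+lq$, so $|l|\le|m|+1$, and
$$\Psi_j+k=\Psi_i\circ(g^l+m)\quad\text{on }\RR.$$
By symmetry we may assume that $d_i\ge d_j$. Then $|\Psi_j(0)+k-\Psi_i(0)|\le3d_iM^{2/5}$. Also $|g^l(0)|<1$, because $g$ has real fixed points. Hence $|m|\le4M^{2/5}$. So the last identity continues analytically to $\Delta$, and univalence of $\Psi_i$ gives $z=g^l(z')+m$. The first two assertions of \eqref{eq-overlap} now follow from \eqref{eq-small}. If $m=0$, then $j-i=lq$ forces $l=0$, which gives the third.

\step{Step 2. A region where one frequency dominates.}
The function $\mathcal M(y)=\max_{\Im z=y}|V(z)|$ is even and logarithmically convex. Let $2\pi K(y)$ be the right derivative of $\log\mathcal M(y)$. It suffices to prove that
\begin{equation}\label{eq-K}
\limsup K(Y)\le1\qquad\text{for every fixed }Y>0.
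\end{equation}
Indeed, the functions $V/\mathcal M(0)$ then form a normal family on $\CC$. Every limit is real, $1$-periodic and bounded by $e^{2\pi|\Im z|}$, so it is a trigonometric polynomial of degree at most $1$.

Suppose instead that $K(Y)\ge1+\kappa$ along a subsequence, for some $\kappa>0$. Put $R=M^{1/10}$, $y_0=Y$ and $y_{i+1}=y_i+2R/K(y_i)$. Stop at the first $i$ for which $K(y_{i+1})\le(1+R^{-2})K(y_i)$. Until then the values $K(y_i)$ grow geometrically, and
$$y_{i+1}\le Y+2R(1+R^2)\le5M^{3/10}.$$
Since $K$ is finite at $5M^{3/10}$, the process does stop. From now on put $K=K(y_i)$ and $y_*=y_i+R/K$. Then
$$K\ge1+\kappa,\qquad Ky_*\to\infty,\qquad\mathcal M(y_*+t/K)\le\mathcal M(y_*)e^{2\pi t+2\pi/R}\quad(|t|\le R).$$
Choose $z_*$ with $0\le\Re z_*<1$, $\Im z_*=y_*$ and $|V(z_*)|=\mathcal M(y_*)=:\eps$. Any limit of $V(z_*+\zeta/K)/V(z_*)$ is an entire function, bounded by $e^{2\pi\Im\zeta}$ and equal to $1$ at the origin. By Liouville's theorem,
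\begin{equation}\label{eq-WV}
V(z_*+\zeta/K)/V(z_*)\to e^{-2\pi i\zeta}\quad\text{locally uniformly.}
\end{equation}
In particular $K\eps=O(|V'(z_*)|)\to0$. Note also that $|V|\le\eps$ on $\Pi_{y_*}$.

\step{Step 3. Two attracting cycles.}
Put $\tilde f=f+\tau$, where $\tau=i\eps/\sum_{j=1}^qd_j^{-1}$, and $\tilde F=\tilde f^q-p$. By Lemma \ref{lem-perturb}, for $z\in\Delta$ and $0\le i\le j\le q$,
\begin{equation}\label{eq-follow}
\tilde f^{j-i}(\Psi_i(z))=\Psi_j(z+O(\eps)).
\end{equation}
The same lemma and \eqref{eq-small} give $\tilde F\circ\Psi=\Psi\circ\tilde g$ on $\Delta$, where
$$\tilde g(z)=z+V(z)+i\eps+o(\eps).$$
Along a subsequence, \eqref{eq-WV} shows that $(\tilde g-\id)(z_*+\zeta/K)/\eps$ tends to $e^{i\vartheta}e^{-2\pi i\zeta}+i$ for some real $\vartheta$. The zeros of this function are real and spaced by $1$, and its derivative at each of them is $-2\pi$. So $\tilde g$ has two attracting fixed points $z_1,z_2=z_*+O(1/K)$ with
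$$z_2-z_1=\frac{1+o(1)}K\qquad\text{and multipliers}\qquad1-(2\pi+o(1))K\eps.$$
The points $\xi_1=\Psi(z_1)$ and $\xi_2=\Psi(z_2)$ are attracting periodic points of $\tilde f$ on the cylinder. Each $\Psi_j$ is real, increasing and univalent, and $\eps=o(y_*)$. So by \eqref{eq-follow}, both cycles lie in the upper half-plane $\mathbb H$.

The two cycles are distinct. Otherwise $\Psi_0(z_2)=\Psi_j(z_1+O(\eps))+k$ for some $0\le j<q$ and $k\in\ZZ$. As $|z_2-z_1|\le(1+\kappa)^{-1}+o(1)$, we would have $m=0$ in \eqref{eq-overlap}. This gives $z_2=z_1+O(\eps)$, contrary to $K\eps\to0$.

Modulo $1$, the map $\tilde f$ has one critical point $c_+$ in $\mathbb H$ and none on $\RR$. Renumbering if needed, we may assume that the cycle of $\xi_1$ does not attract $c_+$.

\step{Step 4. A linearization disc reaches the real line.}
Let $\mu$ be the multiplier of $\tilde F$ at $\xi_1$. Let $\psi$ be the Koenigs parametrization, so that $\psi(0)=\xi_1$ and $\tilde F(\psi(v))=\psi(\mu v)$. Put $\psi_j=\tilde f^j\circ\psi$. Let $D_\varrho$ be the largest disc on which $\psi$ is holomorphic and all the $\psi_j$, $0\le j<q$, take values in $\mathbb H$. By Liouville's theorem, $\varrho<\infty$. The functional equation shows that all these $\psi_j$ are univalent on $D_\varrho$.

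By \eqref{eq-proper}, the formula $\psi(v)=\tilde F^{-1}(\psi(\mu v))$ extends $\psi$ continuously to $\overline D_\varrho$. It extends $\psi$ holomorphically to a larger disc unless some $\psi_j(\partial D_\varrho)$ contains a critical point of $\tilde f$. Such a point would lie in $\overline{\mathbb H}$ and be attracted to the cycle of $\xi_1$, which is excluded. By the maximality of $\varrho$, there is therefore a real point $x=\psi_j(v)$ with $|v|=\varrho$.

\step{Step 5. The contradiction.}
By \eqref{eq-cover} and \eqref{eq-follow}, some iterate of $x$ under $\tilde f$ equals $\Psi(z')$ modulo $1$, where $z'$ is $O(\eps)$-close to $[0,2]$. Put $n=\lceil1/(K\eps)\rceil$, so that $|\mu|^n\le1/2$. In $\Pi_{y_*}\cap\Delta$, the map $\tilde g$ moves points by at most $3\eps$. Since $Ky_*\to\infty$, the first $n$ iterates of $z'$ stay in this set. Thus $z''=\tilde g^n(z')$ satisfies $\Im z''=O(1/K)$.

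On the other hand, modulo $1$ we have $\Psi(z'')=\psi_l(v')$ for some $0\le l<q$ and $|v'|\le\varrho/2$. The univalent map $\psi_l$ omits the point $\tilde f^l(\xi_2)$, which lies at distance $O(d_l/K)$ from $\psi_l(0)=\tilde f^l(\xi_1)$. By the Koebe one-quarter and growth theorems, $\psi_l(v')-\psi_l(0)=O(d_l/K)$. Hence $\psi_l(v')=\Psi_l(z''')$ with $z'''=z_*+O(1/K)$.

Applying \eqref{eq-overlap} to $z''$ and $z'''$, we get $y_*=O(1/K)$. This contradicts $Ky_*\to\infty$ and proves \eqref{eq-K}.
\end{proof}

\section{The \'Ecalle height along the boundary of a tongue}\label{sec-height}

Let $0<b<1$ and $a=a^\pm_{p/q}(b)$, with $q>0$. Put $f=f_{a,b}$ and $F=f^q-p$. Then $F-\id$ vanishes somewhere on $\RR$ but does not change sign, and this property characterizes the boundary of the tongue. Every real cycle has a real attracting direction, and by symmetry the corresponding basin contains both critical points. Hence $f$ has exactly one real cycle, and it consists of double fixed points of $F$ (see \cite[\S3]{Ba}).

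Let $\phi$ be the real attracting Fatou coordinate on the full basin of this cycle. It satisfies $\phi\circ T=\phi$ and $\phi\circ f=\phi+1/q$. Let $J$ be an interval between two consecutive real fixed points of $F$, and let $\psi\colon\RR\to J$ be the inverse of $\phi|_J$. We call
$$H(f)=\sup\{h:\psi\text{ extends holomorphically to }\Pi_h\}$$
the \emph{\'Ecalle height} of $f$; the name is borrowed from antiholomorphic dynamics. The intervals $J$ are permuted cyclically by $f$ modulo $1$, so $H(f)$ does not depend on $J$. Any such extension satisfies $\psi(t+1)=F(\psi(t))$ and takes values in the basin. It therefore satisfies $\phi\circ\psi=\id$ and is univalent.

\begin{lemma}\label{lem-amplitude}
Let $0<b<1$, and let $g$ be a renormalization of $f=f_{a,b}$ of sufficiently large height. Suppose that $V=g-\id$ has minimum $0$ on $\RR$. Then
$$H(f)\asymp1/\max_\RR V.$$
\end{lemma}

\begin{proof}
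Inverting and flipping if needed, we may assume that $q>0$. Put $2\eps=\max_\RR V$.

The map $\psi$ omits the endpoints of $J$. By the one-quarter theorem, $|\psi'|\le4|J|/H(f)$ on $\RR$, and so $|F-\id|\le4|J|/H(f)$ on $J$. Take $J=\Psi((x_0,x_0+1))$, where $x_0\in[0,1)$ is fixed by $g$. Since $\Psi$ has bounded distortion on $[0,2]$, we get $H(f)=O(1/\eps)$.

For the opposite bound, fix a small $\delta$. By Theorem \ref{th-shape} and Lemma \ref{lem-prep}, there is $\zeta\in[-1,1]$ such that
$$g(z+\zeta)-\zeta=z+U(z)\,\eps(1+\cos2\pi z),\qquad U=1+O(\delta).$$
Here the constant $\kappa$ of Lemma \ref{lem-prep} equals $1$ because $\min_\RR V=0$. Lemma \ref{lem-flow}, with $u=\infty$ and $\gamma=\eps$, gives maps $Z$ and $G$ on
$$\Omega_\infty=\{|\Im t|<c(\eps^{-1}+|t|)\}.$$

The sector $\Sigma=\{|\Im t|<c\Re t\}$ is forward invariant under $G$, and $G$ is injective on it. The function $\varphi=\phi\circ\Psi\circ(\zeta+Z)$ is defined on $\Sigma$ and satisfies $\varphi\circ G=\varphi+1$. It is univalent, because any two orbits eventually enter a petal on which $\phi$ is injective. Apply \eqref{eq-koebe} at $t_0=1/\eps$. For a small absolute constant $c'$, the inverse $\varphi^{-1}$ is defined on $D(\varphi(t_0),c'/\eps)$ and takes values in $D(t_0,2c'/\eps)$.

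For $t$ in the latter disc and $j\in\ZZ$, induction gives
$$|G^j(t)-t_0-j|\le2c'/\eps+O(\delta|j|),\qquad\text{where }|j|\le\eps^{-1}+|t_0+j|.$$
So the whole two-sided orbit stays well inside $\Omega_\infty$, if $c'$ and $\delta$ are small compared with $c$. The rule $\varphi^{-1}(t+j)=G^j(\varphi^{-1}(t))$ now extends $\varphi^{-1}$ to $\Pi_{c'/(2\eps)}$. The map $\Psi\circ(\zeta+Z)\circ\varphi^{-1}$ is an extension of $\psi$, and therefore $H(f)\ge c'/(2\eps)$.
\end{proof}

\begin{lemma}\label{lem-monotone}
Fix $p/q$ and a sign, and put $H(b)=H(f_{a^\pm_{p/q}(b),b})$. If $0<H<\infty$ on an open subinterval of $(0,1)$, then $H$ is monotone on it.
\end{lemma}

\begin{proof}
Fix $b$ in this interval, and let $f$ be the corresponding map. For $\nu>0$ put $L_\nu(x+iy)=x+i\nu y$. Take the Beltrami coefficient of $L_\nu\circ\phi$ on the basin, and zero elsewhere. It is invariant under $f$ and $T$, and symmetric with respect to $\RR$. Let $h_\nu$ be the corresponding quasiconformal map that fixes $0$ and $1$. Then $f_\nu=h_\nu\circ f\circ h_\nu^{-1}$ is a real entire map that commutes with $T$ and depends continuously on $\nu$.

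Quasiconformal maps commuting with $T$ satisfy $|\Im h(z)|\le C_h(1+|\Im z|)$. So $\Im f_\nu(z)$ grows at most exponentially in $|\Im z|$, and $f_\nu-\id$ is a trigonometric polynomial. Its degree is $1$, because $f_\nu$ has two simple critical points modulo $1$. Hence $f_\nu$ is conjugate by a real translation to $f_{a(\nu),b(\nu)}$, where $b(\nu)$ is continuous and $b(1)=b$. The conjugacy $h_\nu$ preserves the order on $\RR$, so $a(\nu)=a^\pm_{p/q}(b(\nu))$ with the same sign.

The Fatou coordinate of $f_\nu$ is $L_\nu\circ\phi\circ h_\nu^{-1}$. A continuous right inverse of a holomorphic map is holomorphic. Therefore $\psi$ extends holomorphically to $\Pi_h$ if and only if $h_\nu\circ\psi\circ L_\nu^{-1}$ extends holomorphically to $\Pi_{\nu h}$. This means that
$$H(b(\nu))=\nu H(b).$$
It follows that $\nu\mapsto b(\nu)$ is injective, and so it parametrizes a neighborhood of $b$. Thus $H$ is continuous and strictly monotone near every point of the interval, and hence monotone on it.
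\end{proof}

\section{Renormalization of families and proof of Theorem \ref{th-main}}\label{sec-families}

Fix $r=1/100$.

\begin{definition}\label{def-family}
Let $\beta$ be irrational, and let $0<w\le\min(b_0,1-b_0)$. A \emph{$\beta$-family at $b_0$ of height $M$ and width $w$} consists of:
\begin{itemize}
\item a type such that $\theta=(q\beta-p)/(\hat q\beta-\hat p)$ lies in $(0,1/2)$;
\item a real holomorphic function $A(s,b)$ on $D(\theta,r)\times D(b_0,w)$;
\item a real holomorphic family $g_{s,b}$ of near-rotations of height $M$, with the same parameter domain, such that $g_{s,b}$ has mean $s$.
\end{itemize}
We require that for real $(s,b)$, the map $g_{s,b}$ is a renormalization of $f_{A(s,b),b}$ of the given type. The \emph{central curve} of the family is $h(b)=A(\theta,b)$.
\end{definition}

\begin{theorem}[Inductive step]\label{th-step}
There are absolute constants $M_0$ and $\delta_0\in(0,1)$ such that every $\beta$-family of height $M\ge M_0$ has a \emph{successor}. This is a $\beta$-family at the same point $b_0$, whose data satisfy
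$$A_+(s_+,b)=A(s(s_+,b),b),\qquad|q_+\beta-p_+|\le\tfrac12|q\beta-p|$$
for some holomorphic function $s(s_+,b)$ with values in $D(\theta,r)$. Moreover:
\begin{enumerate}
\item[(a)] If $\theta\ge e^{-M/100}$, then $M_+=3M/2$ and $w_+=w$.
\item[(b)] If $\theta<e^{-M/100}$, then there is $m\ge M/100$ such that
$$M_+=e^{m/2},\qquad w_+=\delta_0w/m^2,\qquad\theta\le e^{-m},\qquad|s(s_+,b)|\le3e^{-m}.$$
\end{enumerate}
\end{theorem}

We call case (b) \emph{resonant}. We take $M_0$ so large that $M_+\ge3M/2$ in this case too. The theorem is proved in \S\ref{sec-step}.

\subsection{The initial family}

\begin{proposition}\label{prop-start}
Let $\alpha$ be irrational and $\bar b<1$. There are an open interval $I\ni\alpha$ and constants $w_*,L>0$ with the following property. For all irrational $\beta\in I$ and all $b_0\in(0,\bar b]$, there is a $\beta$-family at $b_0$ of height $M_0$ and width $\min(w_*,b_0)$ with $|A|\le L$.
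\end{proposition}

\begin{proof}
Fix $b_*\in[0,\bar b]$, and put $a_*=a_\alpha(b_*)$ and $f=f_{a_*,b_*}$. We use the notation of Lemma \ref{lem-affine}. Let $S_j=\sum_{i=1}^j1/d_i$, and put
$$k=S_{q_n}/S_{q_{n+1}}\in[0,1],\qquad\vartheta=-F_{n+1}(0)/\ell>0.$$
We have $|F_{n+1}(0)|\le|F_n^{-1}(0)|$, so $\vartheta\le1+o(1)$ as $n\to\infty$.

For $|v|\le1/2$, let $\tilde F_n,\tilde F_{n+1}$ be the iterates of $f_{a_*+v/S_{q_{n+1}},\,b}$ that correspond to $F_n,F_{n+1}$. Conjugate them by $t\mapsto\ell(1+kv)t$. At $b=b_*$, Lemmas \ref{lem-perturb} and \ref{lem-affine} and the last estimate in \eqref{eq-HY} show that we obtain commuting maps
$$G(t)=t+1+o(1),\qquad\hat G(t)=t-\vartheta+\frac{v(1+k\vartheta)}{1+kv}+o(1).$$
The errors are uniform in $v$ and in $t$ from any fixed disc. Fix a small $\eta$, a large disc, and then a large $n$. By continuity, the errors remain small for complex $b$ in some disc around $b_*$.

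Let $\Phi$ be given by Lemma \ref{lem-fatou} for $G$. Then $E=\Phi\circ\hat G\circ\Phi^{-1}$ commutes with $T$ and extends to a near-rotation of height $M_0$. For real $(v,b)$, the map $\Psi=\ell(1+kv)\Phi^{-1}$ is univalent on $D_{M_0}$ and conjugates $T,E$ to $\tilde F_n,\tilde F_{n+1}$. The first of these relations extends $\Psi$ to an analytic embedding of $\RR$, and the second persists by analyticity. The image is an interval invariant under $\tilde F_n$ and $\tilde F_{n+1}$. It is thus invariant under $T$, and equals $\RR$. So $E$ is a renormalization of type $(p_n,q_n,p_{n+1},q_{n+1})$.

The mean of $E$ is $-\vartheta+v(1+k\vartheta)/(1+kv)+O(\eta)$. At $(v,b)=(0,b_*)$ we conclude from \eqref{eq-rot} that
$$\theta_0:=\frac{q_{n+1}\alpha-p_{n+1}}{q_n\alpha-p_n}=-\vartheta+O(\eta),\qquad\theta_0\in(-1,0).$$
The function $v(1+k\vartheta)/(1+kv)$ has a single zero in $|v|<1/2$, and its modulus is at least $1/3$ on $|v|=1/2$. By Rouch\'e's theorem, we can replace the parameter $v$ by the mean $s\in D(\theta_0,2r)$. If $\theta_0<-1/2$, replace $E$ by $E+1$; otherwise apply the flip. In both cases the new value of $\theta_0$ lies in $(0,1/2)$, and $|\hat q|\le|q|$.

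Restricting the parameters gives the required families for all $\beta$ near $\alpha$ and all $b_0>0$ near $b_*$. It remains to cover $[0,\bar b]$ by finitely many such neighborhoods.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}}

\step{Step 1. Rotation numbers of bounded type.}
Let $\beta\in I$ be of bounded type, and let $0<b_0\le\bar b$. Start with the family from Proposition \ref{prop-start}, of width $w=\min(w_*,b_0)$, and apply Theorem \ref{th-step} repeatedly. The heights tend to infinity, and the central curves $h_n$ are bounded by $L$.

For any type, $q(\hat q\rho-\hat p)-\hat q(q\rho-p)=\pm1$. Since $|\hat q|\le|q|$, this gives
\begin{equation}\label{eq-cf}
|q\rho-p|\le\tfrac23|\hat q\rho-\hat p|\quad\Longrightarrow\quad|\hat q\rho-\hat p|\le\frac3{|q|},\quad\Bigl|\rho-\frac pq\Bigr|\le\frac2{q^2}.
\end{equation}
Take $\rho=\beta$. Since $|q\beta-p|\ge c_\beta/|q|$ for some $c_\beta>0$, we get $\theta\ge c_\beta/3$ at every level. So there are only finitely many resonant levels $n_1<\dots<n_K$. Let $m_1,\dots,m_K$ be the corresponding values of $m$, and put
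$$w_k=w\prod_{i\le k}\delta_0m_i^{-2},\qquad0\le k\le K.$$

For real $b\in D(b_0,w_K)$, formulas \eqref{eq-decay} and \eqref{eq-rot} show that \eqref{eq-cf} also applies to $\rho=\rot f_{h_n(b),b}$. We have $|q|\to\infty$, because $|q\beta-p|\to0$. Therefore $\rot f_{h_n(b),b}\to\beta$, and so $h_n(b)\to a_\beta(b)$. By Vitali's theorem, $h_n$ converges on $D(b_0,w_K)$ to a holomorphic extension of $a_\beta$.

\step{Step 2. Bounds independent of $\beta$.}
Put $\tilde h_k=h_{n_{k+1}}$ for $0\le k<K$, and $\tilde h_K=a_\beta$. Then $\tilde h_k$ is holomorphic on $D(b_0,w_k)$ and bounded by $L$. Every central curve after level $n_k$ has the form $A_{n_k}(s(b),b)$ with $|s(b)|\le3e^{-m_k}$. By the Schwarz lemma in the variable $s$,
$$|\tilde h_k-\tilde h_{k-1}|=O(Le^{-m_k})\quad\text{on }D(b_0,w_k).$$

Since the heights increase, $m_{k+1}\ge e^{m_k/2}/100$. If $M_0$ is large, induction gives $w/w_k\le m_k^3$. Substituting this bound for $k-1$, we obtain
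$$w/w_k=O(m_k^2\log^3m_k)\le C_\sigma m_k^{\sigma-1}.$$
Cauchy's estimates now give
$$|a_\beta^{(l)}(b_0)|\le O(L)\,l!\,w^{-l}\Bigl(1+\sum_ke^{-m_k}C_\sigma^l\,m_k^{(\sigma-1)l}\Bigr).$$
Here $\sum_ke^{-m_k/2}=O(1)$ and $\sup_me^{-m/2}m^{(\sigma-1)l}\le(C'_\sigma)^l(l!)^{\sigma-1}$. This proves \eqref{eq-gevrey} for all $\beta\in I$ of bounded type, with a constant independent of $\beta$.

Every function $a_\beta$ or $a^\pm_{p/q}$ with rotation number in $I$ is a pointwise limit of tongues of bounded type. By the Arzel\`a--Ascoli theorem, it is smooth on $(0,\bar b]$ and satisfies \eqref{eq-gevrey}.

\step{Step 3. The point $b=0$.}
The equation $f_{a(b),b}(\varphi_b(x))=\varphi_b(x+\alpha)$ can be solved in formal power series in $b$, with $\varphi_0=\id$. Indeed, at each order only finitely many Fourier modes occur, and $\alpha$ is irrational. Truncating at order $N$, we get a polynomial $P_N$ such that $f_{P_N(b),b}$ is conjugate, by a map $C^1$-close to the identity, to $x\mapsto x+\alpha+O(|b|^{N+1})$. Monotonicity of the rotation number gives
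$$a_\alpha(b)=P_N(b)+O(|b|^{N+1}).$$
In this step the constants may depend on $\alpha$, $N$ and $l$.

Put $\chi(t)=(a_\alpha-P_N)(bt)$ for $t\in[1/2,1]$. Then $\chi=O(|b|^{N+1})$. By \eqref{eq-gevrey} and evenness of $a_\alpha$, we also have $\chi^{(2l)}=O(1)$. The Landau--Kolmogorov inequality gives $\chi^{(l)}=O(|b|^{(N+1)/2})$. Taking $N=2l$, we see that $a_\alpha^{(l)}(b)\to P_N^{(l)}(0)$ as $b\to0$. Since this holds for every $l$, the function $a_\alpha$ is $C^\infty$ at $0$. \qed

\section{Proof of Theorem \ref{th-step}}\label{sec-step}

Put $u_0=1/\theta>2$, and write $g_{s,b}=\id+s+P_{s,b}$.

\step{Step 1. What has to be constructed.}
For some $\kappa\ge r/(1.4u_0)$ and all $(u,b)\in D(u_0,\kappa u_0)\times D(b_0,w_+)$, we will construct the following real holomorphic objects:
\begin{itemize}
\item a function $s=s(u,b)$ with values in $D(\theta,r)$;
\item near-rotations $E=E_{u,b}$ of height $M_+$ with $|E(0)-u|\le\kappa u_0/5$.
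\end{itemize}
In fact we will always have $\kappa u_0\ge2r$. For real $(u,b)$, we will also construct an analytic diffeomorphism $\psi$ of $\RR$ that extends to a univalent map $D_{M_+}\to D_M$ and satisfies
\begin{equation}\label{eq-psi}
\psi\circ T=g_{s,b}\circ\psi,\qquad\psi\circ E=T\circ\psi\quad\text{on }\RR.
\end{equation}

This is enough. By \eqref{eq-decay}, the mean of $E$ differs from $u$ by at most $\kappa u_0/4$. By Rouch\'e's theorem, it takes each value in $D(u_0,r)$ at a unique $u$, which depends holomorphically on that value and on $b$. Let $k\ge2$ be the integer nearest to $u_0$. For real parameters, $E-k$ is a renormalization with chart $\Psi\circ\psi$ and generators
$$B_+=F,\qquad F_+=BF^{-k}.$$
We have $|q_+|=|\hat q-kq|\ge|q|$, and $\theta_+=u_0-k$ has modulus less than $1/2$. Use the mean of $E-k$ as the new parameter $s_+$, and flip if $\theta_+<0$. This is the successor.

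\step{Step 2. The non-resonant case.}
Take $\kappa=r$ and $s=1/u$. Put
$$G(t)=g_{s,b}(st)/s=t+1+P_{s,b}(st)/s,\qquad|t|<0.98M/\theta.$$
Here $|st|\le0.99M$. By \eqref{eq-decay} and $\theta\ge e^{-M/100}$, the last term is $O(e^{-M/20})$. Apply Lemma \ref{lem-fatou} with $\eta=10^{-3}$, and put
$$E(z)=\Phi(\Phi^{-1}(z)+u),\qquad\psi=s\,\Phi^{-1}.$$
The map $E$ is defined on $D_{0.9M/\theta}\supset D_{1.8M}$. It commutes with $T$, because $G$ commutes with $t\mapsto t+u$. So it extends to a near-rotation of height $3M/2$. Also $|E(0)-u|\le\eta|u|\le\kappa u_0/5$, and $\psi(D_{3M/2})\subset D_M$. For real parameters, $\Phi$ extends to a diffeomorphism of $\RR$ conjugating $G$ to $T$, and \eqref{eq-psi} follows. This proves (a).

From now on $\theta<e^{-M/100}$. We fix a small absolute constant $\delta$, and then take $M_0$ large depending on $\delta$.

\step{Step 3. The nonlinearity is almost constant on a disc in $b$.}
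The parameter disc $D(\theta,r)$ contains $D_{r/2}$. By \eqref{eq-decay} and the Schwarz lemma,
\begin{equation}\label{eq-s}
|P_{s,b}-P_{0,b}|\le e^{-M}|s|\quad\text{on }\Pi_3,\qquad|s|<r/4.
\end{equation}
For real $b\in D(b_0,w)$, put $\eps(b)=\max_\RR|P_{0,b}|$. The map $g_{0,b}$ has mean zero, and so it has a real fixed point. Theorem \ref{th-shape} shows that $\eps(b)>0$ and that for some $x_b\in[-1/2,1/2]$,
\begin{equation}\label{eq-sin}
P_{0,b}(z)=\eps(b)\cos2\pi(z-x_b)+O(\delta\eps(b))\quad\text{on }\Pi_2.
\end{equation}

By \eqref{eq-s}, there is $s^*\in[0,2\eps(b)]$ such that $g_{s^*,b}-\id$ has minimum $0$ on $\RR$. Its maximum is then comparable to $\eps(b)$. The map $f_{A(s^*,b),b}$ lies on the boundary of the $p/q$-tongue. The side is determined by the sign of $q$ and the orientation of the chart. The latter is the sign of $\hat qp/q-\hat p$, so the side does not depend on $b$.

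By Lemmas \ref{lem-amplitude} and \ref{lem-monotone}, $\eps(b)\asymp1/H(b)$, where $H$ is monotone on $(b_0-w,b_0+w)$. Put
$$\eps=\eps(b_0),\qquad\gamma=\max(\eps,\theta)=e^{-m}.$$
Then $m\ge M/100$, and $\eps(b)=O(\gamma)$ on one of the two real radii of $D(b_0,w)$.

Fix $z\in\Pi_2$. The holomorphic function $b\mapsto P_{0,b}(z)$ is bounded by $1$ on $D(b_0,w)$. By \eqref{eq-sin}, it is $O(\gamma)$ on that radius. In the disc slit along the radius, the harmonic measure of the circle seen from $b$ is at most $\frac4\pi\sqrt{|b-b_0|/w}$. The two-constants theorem therefore gives
$$|P_{0,b}(z)|=O\bigl(\gamma^{1-4/(\pi m)}\bigr)=O(\gamma)\qquad\text{for }|b-b_0|\le w/m^2.$$
Put $w_+=\delta w/m^2$. The Schwarz lemma, \eqref{eq-s} and \eqref{eq-sin} now yield
\begin{equation}\label{eq-model}
g_{s,b}(z)-z=s+\eps\cos2\pi(z-x_{b_0})+O(\delta\gamma)
\end{equation}
for $z\in\Pi_2$, $|s|\le3\gamma$ and all complex $b\in D(b_0,w_+)$.

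\step{Step 4. Matching with the model flow.}
Let $c$ be the constant of Lemma \ref{lem-flow}, and put $\kappa=c/1000$. Since $u_0>e^{M/100}$, we have $\kappa u_0\ge2r$. For $u\in D(u_0,\kappa u_0)$ put $s_u=\sqrt{\eps^2+u^{-2}}$; then $|s_u|\le3\gamma/2$. We claim that there are real holomorphic functions $s(u,b)$ and $\zeta(u,b)$, with $|s|\le3\gamma$ and $|\zeta|\le1$, such that
\begin{equation}\label{eq-match}
g_{s,b}(z+\zeta)-\zeta=z+U(z)Q_u(z),\qquad U=1+O(\delta)\quad\text{on }\Pi_{1/20}.
\end{equation}

If $\theta\ge\eps$, take $s=s_u$ and $\zeta=x_{b_0}$. On $\Pi_{1/20}$ we have $|Q_u|\ge|s_u|-1.05\eps\ge\gamma/4$, so \eqref{eq-match} follows from \eqref{eq-model}.

If $\theta<\eps$, then $\gamma=\eps$. After the shift by $x_{b_0}$, apply Lemma \ref{lem-prep} to \eqref{eq-model} for $|s|\le3\eps$. The constant term that it produces is a holomorphic function of $(s,b)$ of the form $s+O(\delta\eps)$. By Rouch\'e's theorem, it equals $s_u$ for a unique $s=s(u,b)$. This gives \eqref{eq-match}.

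Lemma \ref{lem-flow} now provides the maps $Z$ and $G(t)=t+1+O(\delta)$ on $\Omega_u$.

\step{Step 5. The return map.}
The disc $D_*=D(u_0/2,cu_0/10)$ lies in $\Omega_u$ for all our values of $u$. Apply Lemma \ref{lem-fatou} on $D_*$ with $\eta=1/100$. We obtain a Fatou coordinate $\Phi$ for $G$, which we normalize by $\Phi(u_0/2)=u_0/2$.

Put $n=\lfloor u_0/2\rfloor$, $W_0=D(0,\kappa/\gamma)$ and $W_1=D(u,\kappa/\gamma)$. For $0\le j\le n$, the discs of radius $4\kappa(\gamma^{-1}+j)$ centered at $j$ and at $u-j$ lie in $\Omega_u$. On the concentric discs of half this radius, $G$ is univalent by Cauchy's estimate. As $\delta$ is small compared with $\kappa$, induction on $j$ shows that $G^j$ is univalent on $W_0$ and that $G^{-j}$ is defined and univalent on $W_1$. Each of them differs from the translation by $\pm j$ by $O(\delta j)$.

Since $1/\gamma\le u_0$, both $G^n(W_0)$ and $G^{-n}(W_1)$ lie in $D(u_0/2,3\kappa u_0)$. So we can define univalent maps
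$$\Phi_0=\Phi\circ G^n-n\quad\text{on }W_0,\qquad\Phi_1=\Phi\circ G^{-n}+n\quad\text{on }W_1.$$
Both conjugate $G$ to $T$, and
\begin{equation}\label{eq-phase}
|\Phi_1(u)-\Phi_0(0)-u|\le6\eta\kappa u_0+O(\delta u_0)\le\kappa u_0/5.
\end{equation}

Put $M_+=\gamma^{-1/2}=e^{m/2}$. By \eqref{eq-koebe}, the derivatives of $\Phi_0$ and $\Phi_1$ are $1+O(\delta)$ within distance $4M_+$ of the centers of $W_0$ and $W_1$. For $z\in D_{2M_+}$, define
$$\chi(z)=\Phi_0^{-1}(\Phi_0(0)+z),\qquad E(z)=\Phi_1(\chi(z)+u)-\Phi_0(0),\qquad\psi=\zeta+Z\circ\chi.$$
Then $E'=1+O(\delta)$. The map $E$ commutes with $T$, because $G$ commutes with $t\mapsto t+u$. So it extends to a near-rotation of height $M_+$, which is holomorphic in $(u,b)$. The bound on $E(0)-u$ required in Step 1 is \eqref{eq-phase}.

Since $Z'$ and $Z''/Z'$ are $O(\gamma)$, the map $\psi$ is univalent on $D_{M_+}$ and takes values in $D_2$. For real parameters, $\Phi$ extends to a diffeomorphism of $\RR$ conjugating $G$ to $T$, and $\Phi_0,\Phi_1$ agree with this extension. The map $Z$ is a diffeomorphism of $\RR$ with $Z(t+u)=Z(t)+1$. This gives \eqref{eq-psi}, and proves (b) with $\delta_0=\delta$. \qed

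\section{Optimality of the smoothness results}\label{sec-sharp}

\subsection{Proof of Proposition \ref{prop-sharp}}
For an integer $k\ge2$, let $X_k$ be the set of irrational $\alpha$ for which the stated bounds hold. Suppose that $X_k$ is dense in some interval, and choose $p/q$ in this interval with $q\ge3$ odd. By the Arzel\`a--Ascoli theorem, both $a^+_{p/q}$ and $a^-_{p/q}$ are $C^\infty$ near $0$. Their difference is non-negative, so it cannot vanish to an odd order. However, it is known that this difference is $O(|b|^q)$ and is not $O(|b|^{q+1})$; see \cite{Ba}. Hence every $X_k$ is nowhere dense. \qed

\subsection{Corners in the two-harmonic family}
Let $a^+(\bb)$ be the right boundary of the $p/q$-tongue in the family $f_{a,\bb}$. It is a continuous function, and for $a=a^+(\bb)$ we have $F=f_{a,\bb}^q-p\ge\id$ on $\RR$, with equality at the periodic points.

\begin{lemma}\label{lem-corner}
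Every sphere $|\bb|=\varrho$, $0<\varrho<1/20$, contains a point at which $a^+$ is not differentiable.
\end{lemma}

The second step of the proof is an instance of the infinitesimal Thurston rigidity argument; compare \cite{Ep}.

\begin{proof}
\step{Step 1. Two parabolic cycles.}
Suppose that for every $\bb$ on the sphere, the map $f_{a^+(\bb),\bb}$ has just one cycle on the circle. Then this cycle depends continuously on $\bb$. The sum of its $q$ points defines a continuous map $S^3\to\RR/\ZZ$. Replacing $\bb$ by $(e^{2\pi it}b_1,e^{4\pi it}b_2)$ conjugates the map by a translation and shifts the cycle by $-t$. So our map has degree $-q$ on a loop, which is impossible because $S^3$ is simply connected. Hence for some $\bb$ on the sphere, $f=f_{a^+(\bb),\bb}$ has two distinct real cycles. Both have multiplier $1$.

\step{Step 2. The two cycles give different slopes.}
Give the points $x_j=f^j(x_0)$ of either cycle positive weights $w(x_j)$ that are proportional to $1/(f^{j+1})'(x_0)$ and have sum $1$. They satisfy
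\begin{equation}\label{eq-weights}
w(x)=f'(f(x))\,w(f(x)).
\end{equation}
Along the graph of $a^+$, the quantity $F(x_0)-x_0$ is non-negative, and it vanishes at $\bb$. If $a^+$ is differentiable at $\bb$, it follows that
$$da^+(\dot\bb)=-\sum_jw(x_j)\Re\bigl(\dot b_1e^{2\pi ix_j}+\dot b_2e^{4\pi ix_j}\bigr)$$
for both cycles. Change the sign of the weights on the second cycle. Summing over both cycles, we then get $\sum_xw(x)e^{2\pi ikx}=0$ for $|k|\le2$.

Put $R(z)=\sum_xw(x)\,\pi\cot\pi(z-x)$. It decays like $e^{-6\pi|\Im z|}$, while $f'$ grows at most like $e^{4\pi|\Im z|}$. So $Q=f'R\,dz^2$ is a non-zero integrable quadratic differential on $\CC/\ZZ$, with simple poles on the two cycles. Its push-forward is
$$f_*Q=\Bigl(\sum_{f(z)=\zeta}\frac{R(z)}{f'(z)}\Bigr)d\zeta^2.$$
The series converges in $L^1$, and it is the trace of the $1$-form $R\,dz$. By \eqref{eq-proper}, it has no poles at the critical values. Its only poles are the points $f(x)$, with residues $w(x)$. By \eqref{eq-weights}, these are also the poles and residues of $f'R$. Thus $f_*Q-Q$ is holomorphic and integrable on the cylinder, and so $f_*Q=Q$.

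In particular, there is equality in the triangle inequality $\|f_*Q\|_{L^1}\le\|Q\|_{L^1}$. This forces the meromorphic function $f^*Q/Q$ to be non-negative, and hence a positive constant. Then every non-critical preimage of a pole of $Q$ is again a pole. But by Picard's theorem, each point of the cylinder has infinitely many preimages, whereas there are finitely many poles and critical points. So $a^+$ is not differentiable at $\bb$.
\end{proof}

\subsection{Proof of Theorem \ref{th-two}}
For an integer $k>20$, let $X_k$ be the set of irrational $\alpha$ such that $\nabla a_\alpha$ has modulus of continuity $k\omega$ on the ball $|\bb|<1/k$. Suppose that $X_k$ is dense in some interval. Choose $p/q$ in it, and $\alpha_n\in X_k$ decreasing to $p/q$. Then $a_{\alpha_n}\to a^+$ pointwise. The gradients $\nabla a_{\alpha_n}$ are equicontinuous on the ball, and they are uniformly bounded by monotonicity of the rotation number. So $a^+$ is $C^1$ on this ball, contrary to Lemma \ref{lem-corner}. Hence every $X_k$ is nowhere dense. The last assertion of the theorem follows by taking $\omega(t)=1/\log(1/t)$ for small $t$. \qed

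\end{document}
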